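# Gaussian maps and diagonal Frobenius splittings of flag varieties: the conjectures of Wahl and Lakshmibai–Mehta–Parameswaran

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wahl's conjecture for every full flag variety in every characteristic, and for every $G/P$ in good characteristic. We show that it fails for $E_8/P_7$ in characteristic 3. This disproves the Lakshmibai–Mehta–Parameswaran conjecture on Frobenius splittings of $G/P\times G/P$. We also prove that conjecture for orthogonal groups in odd characteristic.

## 1. Introduction

Let $G$ be a simply connected semisimple group over an algebraically closed field $k$ of characteristic $p$, and let $X=G/P$ be a flag variety. Let $\mathcal I$ be the ideal sheaf of the diagonal in $X\times X$. For line bundles $\mathcal L,\mathcal M$ on $X$, the $s$-th Gaussian map is
$$\Gamma_s:H^0\big(X\times X,\ \mathcal I^s\otimes(\mathcal L\boxtimes\mathcal M)\big)\longrightarrow H^0\big(X,\ \mathrm{Sym}^s\Omega_X\otimes\mathcal L\otimes\mathcal M\big).$$

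**Wahl's conjecture** [W]. The map $\Gamma_1$ is surjective if $\mathcal L$ and $\mathcal M$ are ample.

Kumar [K] proved this in characteristic 0. Lakshmibai, Mehta and Parameswaran took up the question for $p>0$ and proposed a stronger statement.

**LMP conjecture** ([LMP]; [BK, §2.C]). The variety $X\times X$ has a Frobenius splitting whose section of $\omega^{1-p}$ vanishes to order $(p-1)\dim X$ along the diagonal.

The LMP conjecture for $X$ implies Wahl's conjecture for $X$ ([LMP] for odd $p$, [LT] in general). For $G/B$ it implies the LMP conjecture for every $G/P$ [LMP, Prop. 2.3].

### Previous results

For $p>0$, both conjectures were known in the following cases:

- minuscule and cominuscule varieties, at least for odd $p$ [MP, LRS, BL, P];
- type $A$ (Lauritzen–Thomsen [LT]) and type $C$ (Thomsen [T]);
- type $G_2$ for $p\ge11$ (Hague [H], who also reports an unpublished $G_2$ construction by Thomsen).

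Thomsen notes that his method does not settle the orthogonal case. To my knowledge, both conjectures were open for full flag varieties of types $B_n$ ($n\ge3$), $D_n$ ($n\ge4$), $E$ and $F$, and no counterexample was known.

### New results

We use Bourbaki's numbering. Let $I$ index the simple roots of the Levi subgroup $L$ of $P$, and let $\Psi$ be the set of positive roots that are not roots of $L$. Write $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. Line bundles $\mathcal L_\lambda$ on $X$ correspond to weights with $\lambda_i=0$ for $i\in I$. Such a bundle is ample when $\lambda_i\ge1$ for all $i\notin I$.

Consider the condition

$$\text{for every }\beta\in\Psi\text{ there is }j\notin I\text{ with }\langle\omega_j,\beta^\vee\rangle\ne0\text{ in }k.\tag{$*$}$$

It holds in all characteristics when $P=B$, because coroots are primitive in the coroot lattice. It holds for all $P$ when $p$ is zero or good, in particular when $p\ge7$.

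**Theorem A.** Assume $(*)$. Let $s\ge1$, with $s=1$ if $G$ has a factor of type $G_2$. Suppose $\lambda_i,\mu_i\ge s$ for all $i\notin I$. Then $\Gamma_s$ is surjective for $\mathcal L_\lambda,\mathcal L_\mu$, and
$$H^q\big(X\times X,\ \mathcal I^{s+1}\otimes(\mathcal L_\lambda\boxtimes\mathcal L_\mu)\big)=0\qquad(q>0).$$
In particular, Wahl's conjecture holds for every $G/B$, and for every $G/P$ in good characteristic.

The bound on $\lambda,\mu$ is already sharp for $\mathbb P^1$. The next theorem shows that $(*)$ cannot simply be dropped.

**Theorem B.** Let $p=3$, let $G$ have type $E_8$, and let $X=G/P_7$. Then $\Gamma_1$ is not surjective for $\mathcal L=\mathcal M=\mathcal L_{\omega_7}$. Hence Wahl's conjecture is false in characteristic 3, and the LMP conjecture is false for $E_8/P_7$ and $E_8/B$ in that characteristic.

**Theorem C.** For odd $p$, the LMP conjecture holds for every $G/P$ of type $B$ or $D$. Together with [LT, T], this proves it for all classical groups in odd characteristic.

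I do not classify all failures. For example, Wahl's conjecture for $p=5$ and simple $G$ is left undecided for exactly two varieties, $E_8/P_4$ and $E_8/P_5$. I also do not decide the LMP conjecture in types $E$ and $F$ for large $p$.

### Method

Feigin, Fourier and Littelmann [FFL] construct bases compatible with the PBW filtration by treating fundamental weights first. They reach all weights through Cartan products, keeping track of leading monomials. The PBW filtration is dual to the order of vanishing at a point of $G/B$, and Hague [H] related it to the order of vanishing along the diagonal.

Theorem A rests on good filtrations, and reaches higher $s$ by taking products, as in [FFL]. The degree-one PBW vectors $e_{-\beta}v_{\omega_j}$ give coordinates on the big cell, and products of these coordinates give all the highest weight vectors we need. They are characteristic-free versions of Kumar's root components [K]. For Theorem C, we write the exponent $(1,\dots,1)$ as a sum of leading exponents of minors. Theorem B concerns a case where the degree-one construction breaks down, and has a separate proof.

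## 2. Preliminaries

Let $B\subset P$ be the Borel subgroup of the negative roots, and let $U$ be the opposite maximal unipotent subgroup. Write $U=N\rtimes U_L$, where $N$ has roots $\Psi$. We identify $N$ with the big cell of $X$. Let $e_\beta$ be Chevalley root vectors and $x_i(t)$ the simple root subgroups.

Write $\nabla(\nu)=H^0(G/B,\mathcal L_\nu)$, and $V(\nu)$ for the Weyl module. A *good filtration* is one with factors $\nabla(\nu)$. A module is *tilting* if it and its dual have good filtrations. We use the following standard facts [J, II.4–5], [M].

**(F1)** If $\nu$ is dominant, $\mathcal L_\nu$ has no higher cohomology on $G/B$. If some $\nu_i=-1$, it has no cohomology at all. For $L$-dominant $\nu$, its cohomology equals that of the bundle on $G/P$ with fibre $\nabla_L(\nu)$.

**(F2)** Good filtrations pass to tensor products, direct summands, and restrictions to Levi subgroups.

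**(F3)** If $M$ has a good filtration, then $\nabla(\nu)$ occurs $\dim\mathrm{Hom}_G(V(\nu),M)$ times. If no weight of $M$ exceeds $\nu$, there is an exact sequence
$$0\to M_1\to M\to\nabla(\nu)\otimes M_\nu\to0$$
in which $M_1$ has a good filtration. Also $\mathrm{End}_G\nabla(\nu)=k$.

**Lemma 1.** Let $\varphi:M\to M'$ be a map of finite-dimensional $G$-modules with good filtrations. If $M^U\to M'^U$ is surjective, so is $\varphi$.

*Proof.* Choose a maximal weight $\nu$ of $M\oplus M'$ and apply (F3) to both modules. Since $\nu$ is not a weight of $M_1$, we have $\varphi(M_1)\subset M_1'$. Moreover $M^U=M_1^U\oplus M_\nu$, and likewise for $M'$. So $M_\nu\to M'_\nu$ and $M_1^U\to M_1'^U$ are onto. The first gives surjectivity on the quotients. By induction on dimension, the second gives surjectivity of $M_1\to M_1'$. ∎

The *shape* of a root in $\Psi$ is its list of coefficients at the $\alpha_i$ with $i\notin I$. As an $L$-module, $\mathfrak n=\mathrm{Lie}\,N$ is the direct sum of the spaces $\mathfrak n_S$ spanned by the root vectors of shape $S$.

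In characteristic 0 each $\mathfrak n_S$ is irreducible, and the Weyl group of $L$ is transitive on the roots of a given shape and length [ABS]. So each shape has a unique *lowest root* $\beta$. For $i\in I$, the weight $\beta-\alpha_i$ is then neither a root nor zero.

**Lemma 2.** Suppose that $(*)$ holds, or that $S$ has only one root length. Then $\mathfrak n_S^*$ is simple, and $\mathfrak n_S^*\cong V_L(-\beta)\cong\nabla_L(-\beta)$.

*Proof.* The three modules have the same character, so it suffices to prove simplicity. With one root length, this follows from transitivity.

Otherwise, let $d\in\{2,3\}$ be the ratio of squared lengths. Irreducibility in characteristic 0 gives a long root $\gamma$ and a short root $\gamma+\alpha$ of shape $S$, with $\alpha$ a root of $L$. For $j\notin I$,
$$\langle\omega_j,(\gamma+\alpha)^\vee\rangle=d\,\langle\omega_j,\gamma^\vee\rangle,$$
so $(*)$ gives $p\neq d$. The relations $[e_\alpha,e_\gamma]=\pm e_{\gamma+\alpha}$ and $[e_{-\alpha},e_{\gamma+\alpha}]=\pm d\,e_\gamma$ now connect the two Weyl orbits in both directions. ∎

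## 3. Proof of Theorem A

### 3.1. Extending functions from the big cell

Let $z_\lambda$ be the highest weight section of $\mathcal L_\lambda$. It trivializes $\mathcal L_\lambda$ on $N$. Define $R(\lambda,\mu)\subset k[N]$ to be the space of $f$ for which
$$f(n_1^{-1}n_2)\;z_\lambda\boxtimes z_\mu$$
extends to a section on $X\times X$. This space contains $1$, is stable under conjugation by $L$, and satisfies
$$R(\lambda,\mu)\,R(\lambda',\mu')\subset R(\lambda+\lambda',\mu+\mu').\tag{1}$$

Say that $f\in k[N]$ has *type* $(\lambda,\mu)$ if it is invariant under conjugation by $U_L$ and, for all $i\notin I$ and $n\in N$,
$$\deg_t f(x_i(t)n)\le\lambda_i,\qquad \deg_t f(nx_i(t))\le\mu_i.$$
We call these the left and right degrees at $i$.

**Lemma 3.** A function of type $(\lambda,\mu)$ lies in $R(\lambda,\mu)$.

*Proof.* Extend $f$ to $U$ by $f(nu)=f(n)$ for $u\in U_L$. The extension is left and right $U_L$-invariant, so the degree bounds hold on $U$ for all $i$. We may work on $G/B\times G/B$, with the function $f(u_1^{-1}u_2)$.

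The complement of $U$ in $G/B$ is the union of the Schubert divisors $D_i$, and $z_\lambda$ vanishes to order $\lambda_i$ on $D_i$. The curves $ux_i(t)B$ meet $D_i$ transversally at $t=\infty$, and these points are dense in $D_i$. Hence $g\in k[U]$ has pole order $\max_u\deg_tg(ux_i(t))$ along $D_i$.

Applying this to each factor shows that the section has no pole along any boundary divisor. ∎

### 3.2. Degree one

Put $\varrho=\sum_{i\notin I}\omega_i$. Below, $df$ denotes the differential at the identity.

**Proposition 4.** Assume $(*)$, and let $\beta$ be the lowest root of a shape. There is $f_\beta\in k[N]$ of weight $-\beta$ with $df_\beta(e_\beta)\ne0$ and of type $(\varrho,\varrho)$, with one exception. For $\beta=3\alpha_1+\alpha_2$ in $G_2$, the type can instead be chosen to be either $(\omega_1,2\omega_1)$ or $(2\omega_1,\omega_1)$.

*Proof.* Take $j\notin I$. Let $v\in V(\omega_j)$ be a highest weight vector and $v^*$ the dual weight functional. Set
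$$f(n)=\langle v^*,\,n\,e_{-\beta}v\rangle.\tag{2}$$
Then $df(e_\beta)=\langle\omega_j,\beta^\vee\rangle$.

The functional $v^*\circ x_i(t)$ has degree at most $\delta_{ij}$ in $t$. On the other side,
$$x_i(t)e_{-\beta}v=(\mathrm{Ad}\,x_i(t)\,e_{-\beta})\,v,$$
and its coefficient of $t^a$ lies in $\mathfrak g_{-\beta+a\alpha_i}v$. For $i\in I$ this vanishes whenever $a>0$. Thus $f$ is $U_L$-invariant. For any $i$ and $a\ge2$, it vanishes unless $\beta-a\alpha_i$ is a positive root involving $\alpha_j$.

If no $\beta-2\alpha_l$ is a positive root, any $j$ supplied by $(*)$ finishes the proof. The remaining pairs $(\beta,l)$ are listed below, with $F_4$ roots written by their coefficients. In each case $l\notin I$, because $\beta-\alpha_l$ is a root.

| Type | $\beta$ | $l$ |
|---|---|---|
| $B_n$ | $\epsilon_a+\epsilon_n$, $a<n$ | $n$ |
| $C_n$ | $2\epsilon_l$ | $l<n$ |
| $F_4$ | $0120,\ 1120,\ 1242$ | $3$ |
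| $F_4$ | $0122,\ 1122,\ 1222$ | $4$ |
| $G_2$ | $2\alpha_1+\alpha_2,\ 3\alpha_1+\alpha_2$ | $1$ |

Apart from $1242$ and the $G_2$ roots, $\beta$ is long and has coefficient 2 at the short root $\alpha_l$. Thus $\langle\omega_l,\beta^\vee\rangle=1$, and $\beta-2\alpha_l$ does not involve $\alpha_l$. Formula (2) with $j=l$ works.

*The root $3\alpha_1+\alpha_2$.* Formula (2) with $j=1$ has $df(e_\beta)=1$ and type $(\omega_1,2\omega_1)$. The function $f(n^{-1})$ has the opposite type.

*The root $2\alpha_1+\alpha_2$.* Let $M=V(\omega_1)$. Its weights are $0$ and the short roots, each of multiplicity one. Let $w$ be a lowest weight vector, of weight $-\beta$.

The vector $w$ generates $M$ under the divided powers of $e_{\alpha_1},e_{\alpha_2}$, so $M_0=e_{\alpha_1}M_{-\alpha_1}$. Conjugating by the Weyl group gives $e_\beta w\ne0$. Let $f(n)$ be the zero weight component of $nw$. Since $-\alpha_2$ and $-2\alpha_1$ are not weights of $M$, the function $f$ has type $(\omega_1,\omega_1)$.

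*The root $1242$.* The nonzero weights of $V(\omega_4)$ are the short roots; choose weight vectors $w_\gamma$. The invariant symmetric form pairs $w_\gamma$ and $w_{-\gamma}$ nontrivially. For nonsimple short positive roots with $\gamma+\gamma'=\beta$, put
$$g_{\gamma,\gamma'}(n)=(w_{-\gamma},\,n\,w_{-\gamma'}).$$
All its left and right degrees are at most 1. Its differential on $e_\beta$ is nonzero, because $\langle\gamma',\beta^\vee\rangle=1$. It remains to arrange $U_L$-invariance.

- If $4\notin I$, take $(\gamma,\gamma')=(1231,0011)$. Both vectors are fixed by $x_1$ and $x_2$.
- If $1\notin I$, take $(\gamma,\gamma')=(1121,0121)$. Both vectors are fixed by $x_2$ and $x_4$.
- If $1,4\in I$, then $(*)$ gives $p\ne2$, since $\beta^\vee$ has coefficients $(1,2,2,1)$. With the second pair, put $f=g_{\gamma,\gamma'}-g_{\gamma',\gamma}$. The group $U_L$ acts with determinant 1 on the plane $\langle w_{-\gamma},w_{-\gamma'}\rangle$, so $f$ is invariant. As $e_\beta$ is skew for the form, $df(e_\beta)=2\,dg_{\gamma,\gamma'}(e_\beta)\ne0$. ∎

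### 3.3. Products

Let $\mathfrak m\subset k[N]$ be the ideal of the identity. The $L$-module generated by $f_\beta$ is a quotient of $V_L(-\beta)$. By Lemma 2, it maps isomorphically onto $\mathfrak n_S^*\subset\mathfrak m/\mathfrak m^2$.

Let $Y$ be the sum of these modules over all shapes. The ring $k[N]$ is a polynomial ring, positively graded by height, and $Y$ is a graded complement to $\mathfrak m^2$ in $\mathfrak m$. So we have $L$-equivariant identifications
$$k[N]=\mathrm{Sym}\,Y,\qquad \mathfrak m^a=\mathrm{Sym}^{\ge a}Y.\tag{3}$$

It follows that $\mathrm{Sym}^a\mathfrak n^*$ has a good $L$-filtration. Indeed, $k[N]=\bigcup_c z_\varrho^{-c}\,\nabla(c\varrho)$. Each eigenspace in $k[N]$ of the connected centre of $L$ is finite-dimensional. Up to a character, it is therefore an $L$-summand of $\nabla(c\varrho)$ for large $c$. Now apply (F2) and (3).

Put $\mathcal J=(\mathcal L_\lambda\boxtimes\mathcal L_\mu)\otimes\mathcal O/\mathcal I^{s+1}$. It is filtered by the bundles $\mathrm{Sym}^a\Omega_X\otimes\mathcal L_{\lambda+\mu}$ with $a\le s$. Filter their fibres by central characters of $L$, and then by good $L$-filtrations. The factors are $\nabla_L(\nu)$ with
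$$\nu=\lambda+\mu-\beta_1-\dots-\beta_a,\qquad\beta_1,\dots,\beta_a\in\Psi.$$
For $i\notin I$ we have $\nu_i\ge2s-2a\ge0$, except in a $G_2$ factor, where $s=1$ and $\nu_i\ge-1$. By (F1), $\mathcal J$ has no higher cohomology and $H^0(\mathcal J)$ has a good filtration.

We claim that the restriction map
$$\nabla(\lambda)\otimes\nabla(\mu)\longrightarrow H^0(\mathcal J)\tag{4}$$
is onto. By (F2) and Lemma 1, it suffices to lift each $U$-invariant weight vector to a $U$-invariant vector.

On $N\times N$, such a vector has the form $f(n_1^{-1}n_2)\,z_\lambda\boxtimes z_\mu$ with $f\in(k[N]/\mathfrak m^{s+1})^{U_L}$. By (3), $f$ has a $U_L$-invariant representative in $\mathrm{Sym}^{\le s}Y$. If there is no $G_2$ factor, then $Y\subset R(\varrho,\varrho)$. By (1), the representative lies in $R(\lambda,\mu)$, which gives the lift.

If there is a $G_2$ factor, then $s=1$, and $f$ is a multiple of $1$ or of some $f_\beta$. Only $\beta=3\alpha_1+\alpha_2$ needs attention. The weight $\lambda+\mu-\beta$ of a $U$-invariant vector is dominant, so $\lambda_1+\mu_1\ge3$. One of the two choices of $f_\beta$ then lies in $R(\lambda,\mu)$.

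This proves the claim. Since $H^0(\mathrm{Sym}^s\Omega_X\otimes\mathcal L_{\lambda+\mu})\subset H^0(\mathcal J)$, the map $\Gamma_s$ is onto. The vanishing statement follows from the long exact sequence, because (4) is onto and neither $\mathcal J$ nor $\mathcal L_\lambda\boxtimes\mathcal L_\mu$ has higher cohomology. ∎

## 4. Proof of Theorem B

Let $p=3$ and let $G$ have type $E_8$. We show that the target of $\Gamma_1$ has the trivial module as a quotient, while its image does not.

The adjoint module $\mathfrak g=\nabla(\omega_8)$ is simple and tilting. The normalized invariant form is unimodular over $\mathbb Z$, so it has dual bases $\{u_a\},\{u^a\}$ over $k$. The Casimir operator $\sum u_au^a$ acts on $\nabla(\nu)$ by $c(\nu)=(\nu,\nu+2\rho)$. For a $G$-module $M$, let $M^\circ$ be the generalized zero eigenspace of this operator. It is a direct summand of $M$.

| $\nu$ | $\dim\nabla(\nu)$ | $c(\nu)$ | $c(\nu)\bmod 3$ |
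|---|---|---|---|
| $\omega_8$ | 248 | 60 | 0 |
| $\omega_1$ | 3875 | 96 | 0 |
| $\omega_7$ | 30380 | 120 | 0 |
| $2\omega_8$ | 27000 | 124 | 1 |
| $\omega_2$ | 147250 | 144 | 0 |
| $\omega_1+\omega_8$ | 779247 | 160 | 1 |
| $\omega_6$ | 2450240 | 180 | 0 |
| $\omega_7+\omega_8$ | 4096000 | 186 | 0 |
| $\omega_3$ | 6696000 | 196 | 1 |
| $2\omega_1$ | 4881384 | 200 | 2 |

Write $[\nu]$ for the Weyl character. We use these standard characteristic-zero decompositions (see [S]):
$$
\begin{aligned}
\Lambda^2[\omega_8]&=[\omega_7]+[\omega_8],\\
\mathrm{Sym}^2[\omega_8]&=[2\omega_8]+[\omega_1]+[0],\\
[\omega_1][\omega_8]&=[\omega_1+\omega_8]+[\omega_2]+[\omega_7]+[\omega_1]+[\omega_8],\\
[\omega_7][\omega_8]&=[\omega_7+\omega_8]+[\omega_6]+[2\omega_8]+[\omega_1][\omega_8],\\
[\omega_1]^2&=[2\omega_1]+[\omega_3]+[\omega_6]+[2\omega_8]+[0]+[\omega_1][\omega_8].
\end{aligned}
$$
For a tilting module $M$, (F3) applied to $M^*$ shows that $\dim\mathrm{Hom}_G(M,k)$ is the coefficient of $[0]$ in the character of $M$.

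**Step 1. We have $\mathrm{Hom}_G(\nabla(\nu),k)=0$ for $\nu\in\{\omega_8,\omega_1,\omega_7,2\omega_8,\omega_2,\omega_1+\omega_8,\omega_6\}$.**

For $\omega_8$ this follows from simplicity. For $2\omega_8$ and $\omega_1+\omega_8$ it follows from the Casimir values.

Put $W=\nabla(\omega_1)$. The tilting module $(\mathrm{Sym}^2\mathfrak g)^\circ$ has factors $k$ and $W$. The factor $k$ splits off, because $248\ne0$ in $k$. Thus $W$ is tilting, and hence simple and self-dual. This handles $\omega_1$.

By (F3), $\nabla(\omega_7)$ is a quotient of $\Lambda^2\mathfrak g$, and $\nabla(\omega_2)$ is a quotient of $(W\otimes\mathfrak g)^\circ$. These are tilting modules whose characters do not contain $[0]$. This handles $\omega_7$ and $\omega_2$.

Finally, $\omega_6$ is the highest weight of $(W\otimes W)^\circ$. So there is a surjection
$$\pi:\mathrm{End}(W)\cong W\otimes W\to\nabla(\omega_6).$$
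It kills $\mathrm{id}_W$, since $\nabla(\omega_6)$ has no invariants. Every invariant functional on $\mathrm{End}(W)$ is a multiple of the trace, and $\mathrm{tr}(\mathrm{id}_W)=3875\ne0$ in $k$. So no nonzero invariant functional factors through $\pi$.

**Step 2. We have $\mathrm{Hom}_G(\nabla(\omega_7+\omega_8),k)\ne0$.**

By (F3), there is an exact sequence
$$0\to\mathfrak g\xrightarrow{\ \delta\ }\Lambda^2\mathfrak g\to\nabla(\omega_7)\to0,$$
and $\mathrm{Hom}_G(\mathfrak g,\Lambda^2\mathfrak g)$ is one-dimensional. So we may take $\delta$ to be the transpose of the bracket, $\delta(x)=\sum u_a\wedge[u^a,x]$.

The composite of $\delta$ with the bracket is the Casimir operator on $\mathfrak g$, which is $60=0$. Therefore the bracket factors through a nonzero map $\nabla(\omega_7)\to\mathfrak g$. This gives a nonzero invariant functional on $\nabla(\omega_7)\otimes\mathfrak g$.

The kernel of $\nabla(\omega_7)\otimes\mathfrak g\to\nabla(\omega_7+\omega_8)$ has a good filtration whose factors are the seven modules of Step 1. The functional therefore vanishes on this kernel and descends to the quotient.

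**Step 3. The target of $\Gamma_1$ has a trivial quotient.**

There are three shapes for $P_7$. Their lowest roots, with $\theta$ the highest root, are
$$\alpha_7=2\omega_7-\omega_6-\omega_8,\qquad(0,1,1,2,2,2,2,1)=\omega_7-\omega_1,\qquad\theta-\alpha_8=\omega_7-\omega_8.$$
There is only one root length, so Lemma 2 applies. By (F1), $H^0(X,\Omega_X\otimes\mathcal L_{2\omega_7})$ has a filtration with factors
$$\nabla(\omega_6+\omega_8),\qquad\nabla(\omega_1+\omega_7),\qquad\nabla(\omega_7+\omega_8).$$
Their Casimir values are $248$, $224$ and $186$. Only the last is divisible by 3, so the last factor is a direct summand. Step 2 gives the trivial quotient.

**Step 4. The image of $\Gamma_1$ has no trivial quotient.**

Exchanging the factors of $X\times X$ acts by $-1$ on $\mathcal I/\mathcal I^2$. Since $p$ is odd, the image of $\Gamma_1$ is a quotient of $\Lambda^2\nabla(\omega_7)$. It is thus a quotient of $\Lambda^2(\Lambda^2\mathfrak g)$, which is tilting as a summand of $\mathfrak g^{\otimes4}$.

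In characteristic 0, $\Lambda^2\mathfrak g$ is the sum of two non-isomorphic orthogonal irreducible modules. It has no invariant alternating form. So $[0]$ does not occur in the character of $\Lambda^2(\Lambda^2\mathfrak g)$, and this module has no trivial quotient in characteristic 3.

Steps 3 and 4 show that $\Gamma_1$ is not surjective. The failure of the LMP conjecture follows from the implications recalled in §1. ∎

## 5. Proof of Theorem C

On a smooth variety, sections of $\omega^{1-p}$ correspond to maps $F_*\mathcal O\to\mathcal O$. Write $\mathrm{Tr}$ for the value of the map at $1$. On a product, $\mathrm{Tr}$ can be computed one factor at a time. We use two facts.

- On a complete variety, a section is a nonzero multiple of a splitting exactly when its trace is nonzero. Equivalently, its expansion in local parameters $t_i$ at a point contains $\prod t_i^{p-1}$ [BK, §1.3].
- On a full flag variety, $(f,g)\mapsto\mathrm{Tr}(fg)^p$ is a nondegenerate invariant pairing on the Steinberg module $\mathrm{St}=\nabla((p-1)\rho)$ [BK, §2.3]. This module is simple, and it is projective over the restricted enveloping algebra [J, II.10].

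### 5.1. The section

Let $p$ be odd and $m\ge5$. Give $E=k^m$ the quadratic form $q=\sum x_i^2$, and put $n=\lfloor(m-1)/2\rfloor$. It suffices to treat the full flag variety $X$. Its points are the isotropic flags $F_1\subset\dots\subset F_n$.

Put $\mathcal D_j=\det F_j^*$. In the variety of all flags of these dimensions, $X$ is the zero scheme of a section of $\mathrm{Sym}^2F_n^*$. Adjunction gives
$$\omega_X^{-1}=\bigotimes_j\mathcal D_j^{\,e_j},\qquad e_j=2\ \ (j<n),\qquad e_n=m-2n.$$

For $3\le c\le m$, put $j=\lfloor(c-1)/2\rfloor$. Let $\eta_c(F,F')$ be the minor of the $m\times2j$ matrix $(F_j\,|\,F'_j)$ on the rows
$$\{1,\dots,j\}\cup\{c-j,\dots,c-1\}.$$
It is a section of $\mathcal D_j\boxtimes\mathcal D_j$ vanishing to order at least $j$ along the diagonal. Each $j$ occurs $e_j$ times, and $\sum je_j=\dim X$. Hence
$$\sigma=\prod_{c=3}^m\eta_c$$
is an anticanonical section on $X\times X$ vanishing to order at least $\dim X$ along the diagonal. We show that this order is exactly $\dim X$ and that $\mathrm{Tr}(\sigma^{p-1})\ne0$.

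### 5.2. The leading monomial

This calculation is a relative version of the residual normal crossing calculations in [LMP, T].

Let $a_j$ and $b_j$ be the minors of $F_j$ on the first $j$ rows and the last $j$ rows. Where all $a_j\ne0$, the flag is given by a unique lower unitriangular $m\times n$ matrix $(y_{il})$. Its columns satisfy the equations $(y_l,y_j)=0$ for $l\le j\le n$.

The Jacobian of these equations with respect to the $y_{il}$ with $i+l>m$ is block triangular. Its determinant is $\pm2^nJ$, where $J=\prod_jb_j/a_j$. So, where $J\ne0$, the entries $y_{il}$ with $l<i$ and $i+l\le m$ are étale coordinates on $X$. Let $dy$ be the wedge of their differentials. By adjunction, up to a nonzero constant,
$$\prod_ja_j^{e_j}=J\,(dy)^{-1}.\tag{5}$$

Near the diagonal, use these coordinates together with $\xi_{il}=y'_{il}-y_{il}$, for the same indices. In $\eta_c$, subtract each column $y_l$ from $y'_l$. Modulo the $\xi_{il}$ with $i+l<c$, the upper right block becomes zero and the lower right block becomes antitriangular. The upper left block is unitriangular. Thus
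$$\eta_c\equiv\pm\prod_{l<i,\ i+l=c}\xi_{il}.$$

Order monomials in $\xi$ lexicographically, giving priority to variables with smaller $i+l$. The displayed product is then the smallest monomial in the lowest-degree part of $\eta_c$. So $\prod_c\eta_c^{p-1}$ contains $\prod\xi_{il}^{p-1}$ with coefficient 1. In particular, $\sigma$ has order exactly $\dim X$ along the diagonal.

By (5), the coefficient of $\prod\xi_{il}^{p-1}(d\xi)^{1-p}$ in $\sigma^{p-1}$ is a nonzero multiple of $\tau^{p-1}$, where
$$\tau=J^2(dy)^{-1}=\prod_{j=1}^n b_j\,a_j^{e_j-1}.$$
By the local criterion, it remains to prove that $\mathrm{Tr}_X(\tau^{p-1})\ne0$.

### 5.3. The trace on $X$

Put $r=n+1\ge3$ and $d=m-r$. Write $E=E_1\perp E_2$, using the first $d$ and the last $r$ coordinates. Let $K=SO(E_2)$. Fix an injection $\iota:E_1\to E_2$ with $q(\iota v)=-q(v)$. Taking graphs gives an open immersion
$$K\times\mathrm{Fl}(E_1)\hookrightarrow X,\qquad(g,H_\bullet)\mapsto\big(\{v+g\iota v:v\in H_j\}\big)_{j\le n}.$$

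On this open set $\mathcal D_j=\det H_j^*$. Trivialize $\omega_K$ by an invariant volume form. All units on $K\times\mathrm{Fl}(E_1)$ are constant, so the resulting identification of anticanonical bundles is unique up to a scalar.

Let $\mathrm{St}_i$ be the Steinberg module of $SL(E_i)$, realized on $\mathrm{Fl}(E_i)$. Put
$$a=\prod_{j<d}a_j^{p-1}\in\mathrm{St}_1,\qquad b=\prod_{j<r}b_j^{p-1}\in\mathrm{St}_2.$$
Then $\tau^{p-1}(g,H)=a(H)\,b(g\iota H)$.

The section $a$ is an eigenvector for the stabilizer of a coordinate flag $H^0$ in $E_1$. Since $\mathrm{St}_1^*$ has a unique line stable under this Borel subgroup, pairing with $a$ is a nonzero multiple of evaluation at $H^0$. Taking the trace along $\mathrm{Fl}(E_1)$ therefore leaves the function
$$\phi(g)=b(g\iota H^0)$$
on $K$, up to a nonzero scalar. Define
$$\Theta:k[K]\to k[K],\qquad\Theta(f)=\mathrm{Tr}_K(f\,\mathrm{vol}^{1-p})^p.$$
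We must show that $\Theta(\phi)\ne0$.

The flag $\iota H^0$ consists of nondegenerate subspaces, and so does the flag whose stabilizer fixes the line $kb$. Both therefore lie in the dense $K$-orbit on $\mathrm{Fl}(E_2)$. As $\mathrm{St}_2$ is simple, the left and right $K$-translates of $\phi$ span all matrix coefficients of $\mathrm{St}_2$ on $K$. The operator $\Theta$ commutes with translations. So it suffices to find one matrix coefficient that it does not kill.

The operator $\Theta$ is nonzero, left invariant and $k[K]^p$-linear. It is therefore the invariant differential operator given by a nonzero element $\varepsilon$ of the restricted enveloping algebra $u(\mathfrak k)$. Its values are $p$-th powers, so $\mathfrak k\varepsilon=0$. Thus $\varepsilon$ spans the one-dimensional space of left integrals of $u(\mathfrak k)$. Consequently
$$\varepsilon M=M^{\mathfrak k}$$
for every free $u(\mathfrak k)$-module $M$, and hence for every projective one.

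The module $\mathrm{St}_2$ is projective over $u(\mathfrak{sl}(E_2))$, which is free over $u(\mathfrak k)$. So $\mathrm{St}_2$ is projective over $u(\mathfrak k)$. It also has a nonzero $K$-invariant vector, namely
$$w_0=\prod_{j<r}\mathrm{Gram}_j^{(p-1)/2},$$
where $\mathrm{Gram}_j$ is the Gram determinant of the $j$-th subspace of a flag in $E_2$.

Hence $w_0=\varepsilon w$ for some $w\in\mathrm{St}_2$. Choose a functional $\ell$ with $\ell(w_0)=1$. Then $\Theta$ sends the matrix coefficient $g\mapsto\ell(gw)$ to $g\mapsto\ell(gw_0)=1$.

So $\Theta(\phi)\ne0$, and a multiple of $\sigma^{p-1}$ is the required splitting. ∎
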